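\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\sln}[1]{\mathfrak{sl}_{#1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Heis}{\mathsf{H}}
\newcommand{\Fock}{\mathsf{F}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}

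\title{Chiral Algebras and Higgs Branches of\\ Argyres-Douglas Theories of Type $(A_{n-1},A_{m-1})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\B_p$-algebras are the chiral algebras of the Argyres-Douglas theories of type $(A_1,A_{2p-3})$. We construct their counterparts for type $(A_{n-1},A_{m-1})$, for all $n$ and $m$ and with an arbitrary regular puncture. The construction uses the semisimplification of the category of tilting modules for quantum $\sln{n}$.

We prove that these vertex operator algebras are simple, strongly finitely generated and quasi-lisse, and we compute their characters and associated varieties. Without regular puncture the associated variety is the hypertoric variety predicted to be the Higgs branch, as the conjecture of Beem and Rastelli requires.
\end{abstract}

\section{Introduction}

Auger, Creutzig, Kanade and Rupert \cite{ACKR} studied the $\B_p$-algebras of \cite{CRW} as a model case for the chiral algebras of Argyres-Douglas theories. Two of their tools were extensions by Fock modules and the semisimplification of a quantum group category. We show that a combination of these tools produces vertex algebras for the whole type $A$ family, and that one can then determine their geometry.

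\subsection{Chiral algebras and Higgs branches}

A four-dimensional $\mathcal N=2$ superconformal field theory has a chiral algebra whose character is the Schur index \cite{BL+}. Beem and Rastelli conjecture that the associated variety of this vertex algebra is the Higgs branch \cite{BR}. In particular the algebra should be quasi-lisse \cite{AK}, that is, its associated variety should have finitely many symplectic leaves.

Let $d=\gcd(n,m)$. The Higgs branch of the $(A_{n-1},A_{m-1})$ theory is predicted to be the Coulomb branch of the abelian quiver gauge theory whose quiver is the complete graph on $d$ vertices with edge multiplicity $nm/d^2$ \cite{GMW}. On the vertex algebra side the situation is as follows.
\begin{itemize}
\item For $d=1$ the chiral algebra is a principal $W$-algebra at boundary admissible level \cite{SXY}, and its variety is a point \cite{A1}.
\item For $n=2$ and even $m$ it is a $\B_p$-algebra. These are subregular $W$-algebras at admissible level \cite{ACKR,ACGY}, so \cite{A1} applies again.
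\item If $n$ divides $m$, Creutzig \cite{C} built a candidate from the Feigin-Tipunin algebras. Its character is the Schur index of Buican and Nishinaka \cite{BN}.
\end{itemize}
Creutzig asked whether his algebras are quasi-lisse and how to proceed if $d\notin\{1,n,m\}$ \cite[Questions 2 and 6]{C}. He also conjectured that there is a simple version for every nilpotent element. The difficulty is that the relevant level $-n+n/(n+m)$ of $\sln{n}$ is not admissible for $d>1$. See \cite{SYZ,ADS} for recent work on affine vertex algebras at such levels, and \cite{XY} for the description of the physical theories by gauging.

\subsection{Negligible objects and Fock modules}

Creutzig's proposal was to start from a vertex algebra with an action of $SL_n$ and to replace weight spaces by Fock modules. In general the group that is needed is $SL_d$. We find it in the semisimplification of tilting modules for quantum $\sln{n}$, which was described by Brundan, Entova-Aizenbud, Etingof and Ostrik \cite{BEEO}. The tilting modules come from chiral differential operators on $SL_n$, whose relation to quantum groups has been used in \cite{Z,M}.

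To study the resulting algebras we invert a field and obtain a free field realization of the kind proposed by Beem, Meneghelli and Rastelli \cite{BMR}. This describes an open part of the associated variety. The main step is to show that this part is dense (Lemma \ref{lem:special}).

\subsection{Results}

Fix $n\geq2$ and $m\geq1$, let $\g=\sln{n}$, and set
\[
d=\gcd(n,m),\qquad n=da,\qquad m=db,\qquad u=a+b,\qquad k=-n+\frac au .
\]
Let $P=\ZZ^d/\ZZ(1,\dots,1)$ be the weight lattice of $\sln{d}$ and $\h=P\otimes\CC$. Let $E_\nu$, $\nu\in P^+$, be the simple $SL_d$-modules, with weight spaces $E_\nu(\mu)$. Repeating each entry of $\mu\in P$ exactly $a$ times gives a weight $\hat\mu$ of $\g$. Let $\Fock_\mu$ be the Fock module of conformal weight $-u(\mu,\mu)/2$ over the Heisenberg algebra $\Heis$ of rank $d-1$. We write $\VV_k(\lambda)$ and $\LL_k(\lambda)$ for the Weyl and simple modules of $\widehat\g$ whose top is the simple $\g$-module $V_\lambda$. For nilpotent $f\in\g$ we write $H_f$ for quantum Hamiltonian reduction and $S_f$ for the Slodowy slice.

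Let $\ev$ be the ring homomorphism from characters of $SL_n$ to characters of $SL_d$ that sends $\Lambda^r\CC^n$ to $\Lambda^{r/a}\CC^d$ if $a$ divides $r$, and to zero otherwise. Write $\ev(V_\lambda)=\sum_\mu c_\lambda(\mu)\zeta^\mu$.

\begin{theorem}\label{thm:A}
For every nilpotent $f\in\g$ the module
\begin{equation}\label{eq:decomp}
\A^f=\bigoplus_{\nu\in P^+}\bigoplus_{\mu\in P}H_f(\LL_k(\hat\nu))\otimes E_\nu(\mu)\otimes\Fock_\mu
\end{equation}
has the structure of a simple $\frac12\ZZ_{\geq0}$-graded vertex operator algebra with one-dimensional weight zero space. It is a conformal extension of $H_f(\LL_k(0))\otimes\Heis$, and $\A^f\cong H_f(\A^0)$. Its character, without the factor $q^{-c/24}$, is
\begin{equation}\label{eq:char}
\ch[\A^f]=\frac{1}{(q;q)_\infty^{d-1}}\sum_{\lambda}\ch[H_f(\VV_k(\lambda))]\sum_{\mu\in P}c_\lambda(\mu)\,q^{-u(\mu,\mu)/2}\zeta^\mu ,
\end{equation}
where $\lambda$ runs over the dominant integral weights of $\g$.
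\end{theorem}

The element $f$ labels the regular puncture. For principal $f$ there is no regular puncture, and we write $\A(n,m)$ for $\A^f$. Adding the central charges of the principal $W$-algebra and of $\Heis$ gives
\[
c(\A(n,m))=d-1-\frac{(n-1)(m-1)(nm+n+m)}{n+m}.
\]

\begin{theorem}\label{thm:B}
The algebras $\A^f$ are strongly finitely generated and quasi-lisse. Moreover:
\begin{enumerate}
\item The associated variety $X$ of $\A^0$ is irreducible. It has a dense open subset isomorphic to the variety $Z_\sigma$ of Section \ref{sec:points}. The associated variety of $\A^f$ is $X\times_\g S_f$.
\item The associated variety of $\A(n,m)$ has coordinate ring $\bigoplus_{\mu\in P}\CC[\h]\,t_\mu$, with
\begin{equation}\label{eq:coulomb}
t_\mu t_\nu=\prod_{\alpha>0}\alpha^{\frac{ab}{2}\left(|(\alpha,\mu)|+|(\alpha,\nu)|-|(\alpha,\mu+\nu)|\right)}\;t_{\mu+\nu}.
\end{equation}
Here $\alpha$ runs over the positive roots of $\sln{d}$, and $t_\mu$ has weight $\frac{ab}{2}\sum_{\alpha>0}|(\alpha,\mu)|$.
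\end{enumerate}
\end{theorem}

By \cite[Section 4]{BFN}, the ring \eqref{eq:coulomb} is the Coulomb branch of the complete graph on $d$ vertices with edge multiplicity $ab=nm/d^2$. So it is the predicted Higgs branch. When $\A(n,m)$ is integer graded, it follows from \cite{AK} that its character at $\zeta=1$ solves a modular linear differential equation and that it has finitely many simple ordinary modules.

\subsubsection{Examples}

For $d=1$ we recover the reductions of boundary admissible affine vertex algebras. For $a=1$, \eqref{eq:char} is the Schur index of \cite{BN} in the form given in \cite{C}. Theorem \ref{thm:A} then gives the simple algebras conjectured there in type $A$. In particular $\A(2,2p-2)$ has the character of $\B_p$, and its variety is the surface $xy=j^{p-1}$.

The first case with $d\notin\{1,n,m\}$ is $(A_3,A_5)$. The algebra $\A(4,6)$ has central charge $-50$. Its variety is $xy=j^6$, with $x$ and $y$ of weight three.

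The four-dimensional theories have no mathematical definition, so the identification with their chiral algebras rests on the agreement of these invariants. The central charge and the variety are symmetric in $n$ and $m$. We do not prove the expected isomorphism $\A(n,m)\cong\A(m,n)$.

\section{Background}

Let $Q$ and $\rho$ be the root lattice and the Weyl vector of $\sln{d}$, let $\mathbb T\subset SL_d$ be the maximal torus, and let $\rho_\g$ be the Weyl vector of $\g$. Put $G=SL_n$. We have
\begin{equation}\label{eq:hat}
(\hat\mu,\hat\nu)=a(\mu,\nu),\qquad(\hat\mu,\rho_\g)=a^2(\mu,\rho).
\end{equation}

\subsection{Associated varieties and Hamiltonian reduction}

For a vertex algebra $V$ let $R_V=V/C_2(V)$, and let $X_V$ be its reduced spectrum. If $V$ is non-negatively graded with one-dimensional weight zero space, lifts of homogeneous generators of $R_V$ strongly generate $V$. A point of $X_V$ is a functional $\varphi$ on $V$ with $\varphi(\mathbf 1)=1$ and
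\begin{equation}\label{eq:point}
\varphi\circ Y(v,z)=\varphi(v)\varphi+O(z^{-1})\qquad(v\in V).
\end{equation}
If $V$ is simple then $Y(v,z)w\neq0$ for all non-zero $v,w$ \cite[Proposition 11.9]{DL}.

\begin{proposition}\label{prop:DS}\textup{\cite{A1}, \cite[Section 6]{A2}}
\begin{enumerate}
\item On direct limits of ordinary $\widehat\g$-modules, the reduction complex has cohomology only in degree zero. So $H_f$ is exact.
\item If such a module $V$ is a vertex algebra on which $\widehat\g$ acts by currents, then $R_{H_f(V)}\cong R_V\otimes_{\CC[\g]}\CC[S_f]$.
\item The simple affine vertex algebra $L_{-a+a/u}(\sln{a})$ has the nilpotent cone as associated variety, since $u>a$.
\end{enumerate}
\end{proposition}

The module $H_f(\VV_k(\lambda))$ has finite-dimensional $L_0$-eigenspaces. Its conformal weights are at least
\begin{equation}\label{eq:bound}
\frac{u}{2a}(\lambda,\lambda+2\rho_\g)-(\lambda,\rho_\g)=\frac{u}{2a}(\lambda,\lambda)+\frac ba(\lambda,\rho_\g).
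\end{equation}
We use the Dynkin grading, so the weight one fields of $W^k(\g,f)=H_f(\VV_k(0))$ are primary.

\subsection{Tilting modules at negative level}

Let $\sU$ be the affine vertex algebra of $\g$ at the dual level $-n-a/u$. It is simple. Its finite length ordinary modules form a ribbon category. By Kazhdan and Lusztig \cite{KL}, this category is equivalent to that of finite-dimensional modules for Lusztig's quantum group at $\mathsf q=e^{-\pi iu/a}$. In type $A$ this holds at every negative shifted level. Note that $\mathsf q^2$ has order $a$.

We recall how the tensor structure arises \cite{KL,H}. A \emph{block} is a map from $T_1\otimes\dots\otimes T_r$ to the completion of a module $T$ that satisfies the Ward identities at distinct points $z_1,\dots,z_{r-1},0$. Blocks form a vector bundle of finite rank with the Knizhnik-Zamolodchikov connection, which has regular singularities. Its flat sections are the compositions of a morphism $T_1\boxtimes\dots\boxtimes T_r\to T$ with a product of the universal intertwining operators $\Y$. Associativity and braiding are given by analytic continuation of flat sections.

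Let $\Delta(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$ be the Weyl, dual Weyl and indecomposable tilting modules, and let $\T$ be the category of tilting modules. We use the following standard facts \cite{An,Do}. There are no extensions of $\Delta(\lambda)$ by $\nabla(\lambda')$. The module $\Delta(\lambda)$ embeds in $T(\lambda)$ with Weyl filtered quotient. The objects of $\T$ are the sums of summands of tensor products of the exterior powers $\Lambda^r$. The quotient $\T^{\mathrm{ss}}$ by negligible morphisms is a semisimple ribbon category whose simple objects are the $T(\lambda)$ of non-zero dimension \cite{EO}.

\subsection{The Heisenberg vertex operator algebra}

The algebra $\Heis$ has generators $J_\beta$, $\beta\in\h$, with
\[
J_\beta(z)J_{\beta'}(w)\sim-\frac{(\beta,\beta')}{u(z-w)^2},
\]
and the standard conformal vector. The zero mode of $J_\beta$ acts on $\Fock_\mu$ by $(\beta,\mu)$, and we call $\mu$ the charge. The $\Fock_\mu$ with $\mu\in P$ span a pointed braided category $\Heis\text{-Mod}$ with quadratic form $e^{-\pi iu(\mu,\mu)}$. Its tensor structure is described by blocks in the same way as above.

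\subsection{Chiral differential operators}

Let $\D$ be the algebra of chiral differential operators on $G$ at level $k$. The algebra $\D^f=H_f(\D)$ is the equivariant $W$-algebra.

\begin{proposition}\label{prop:cdo}\textup{\cite{AG,Z}, \cite[Sections 5 and 6]{A2}}
The vertex algebra $\D^f$ is simple and is a conformal extension of $W^k(\g,f)\otimes\sU$. It has an increasing filtration by bimodules with quotients $H_f(\VV_k(\lambda))\otimes\nabla(\lambda^*)$, one for each dominant integral $\lambda$.
\end{proposition}

The filtration for general $f$ is obtained from the one for $f=0$ by exactness of $H_f$. In particular
\begin{equation}\label{eq:sing}
\Hom_\sU(\Delta(\lambda^*),\D^f)\cong H_f(\VV_k(\lambda)).
\end{equation}

\section{From tilting modules to Fock modules}

Put $T_\nu=T(\hat\nu)^*$. The description of $\T^{\mathrm{ss}}$ in the next proof is essentially that of \cite{BEEO}. We include an argument because we need the precise braiding.

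\begin{proposition}\label{prop:Phi}
The simple objects of $\T^{\mathrm{ss}}$ are the $T_\nu$ with $\nu\in P^+$. There is a braided tensor functor $\Phi:\T\to\T^{\mathrm{ss}}\to\Heis\text{\rm-Mod}$ with
\[
\Phi(T_\nu)=\bigoplus_{\mu}E_\nu(\mu)\otimes\Fock_\mu .
\]
After twisting by an abelian $3$-cocycle on $P/Q$, the second arrow is restriction from $SL_d$ to $\mathbb T$. The multiplicity of $\Fock_\mu$ in $\Phi(T)$ is the coefficient of $\zeta^\mu$ in $\ev(T^*)$.
\end{proposition}

\begin{proof}
Restrict to the Levi subgroup with $d$ blocks of size $a$. Then $\Lambda^r$ becomes the sum of the $\Lambda^{r_1}\otimes\dots\otimes\Lambda^{r_d}$ with $\sum r_i=r$. Such a summand is negligible unless every $r_i$ is $0$ or $a$. Hence a tilting module $T$ restricts to the sum of a negligible module and of one-dimensional modules of weights $\hat\mu$, whose multiplicities are the coefficients of $\ev(T)$. The latter modules have dimension $\mathsf q^{2(\hat\mu,\rho_\g)}=\pm1$, with a sign that depends only on $\mu+Q$. So for indecomposable $T$, the character $\ev(T)$ has non-negative coefficients whose sum is $\pm\dim T$.

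Thus $\ev$ kills negligible modules. Its kernel is generated by the negligible modules $\Lambda^r$ with $a\nmid r$. Therefore $\ev$ identifies the Grothendieck ring of $\T^{\mathrm{ss}}$ with that of $SL_d$. The character $\ev(T(\hat\nu))$ has leading term $\zeta^\nu$, so these characters form a basis. This proves the first claim.

Both $\T^{\mathrm{ss}}$ and $\Heis$-Mod are graded by $P/Q$. Twist both by an abelian $3$-cocycle with quadratic form $e^{\pi iu(\mu,\mu)}$. The second becomes $\mathrm{Rep}\,\mathbb T$. By \eqref{eq:hat}, the ribbon twist of $T(\hat\nu)$ becomes $e^{-2\pi iua(\nu,\rho)}$. This is a character of $P/Q$, so the first category becomes symmetric.

Let $E=\Lambda^a$. The composition $\Lambda^{ra}\to E^{\otimes r}\to\Lambda^{ra}$ of splitting and multiplication is a quantum multinomial coefficient, equal to $\pm r!$ at $\mathsf q$. So $\Lambda^{ra}$ is a summand of $E^{\otimes r}$, and $E$ generates the category. The length of $E^{\otimes r}$ is at most $d^r$. By Deligne's theorem \cite{D} there is a fibre functor to super vector spaces. Let $E$ have dimension $(d_0|d_1)$ there, so that $|d_0-d_1|=d$. The length of $E^{\otimes r}$ over $\mathfrak{gl}(d_0|d_1)$ has exponential growth rate $d_0+d_1$ \cite{BeR}. Hence $d_0+d_1\leq d$, and $E$ is purely even or purely odd.

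Up to the parity of $E$, the category is thus that of representations of a reductive subgroup of $GL_d$ that is irreducible on $E$. Its ring of class functions is a domain of dimension $d-1$, so it is connected of rank $d-1$. Its centre is finite because $E^{\otimes d}$ contains the unit. Hence it is $SL_d$.

The summand $\Lambda^{ra}$ of $E^{\otimes r}$ has dimension $\binom dr$, so it is $\Lambda^r\CC^d$. It follows that $\ev$ is the character map and that $T(\hat\nu)$ corresponds to $E_\nu$. The twisted braiding acts by $1$ on the summand of $E\otimes E$ that contains the highest weight, again by \eqref{eq:hat}. This summand is $\mathrm{Sym}^2\CC^d$, so $E$ is even.

Now apply the duality automorphism of $SL_d$, restrict to $\mathbb T$ and undo the twist.
\end{proof}

The functor $\Phi$ can be applied to vertex algebras.

\begin{lemma}\label{lem:transport}
Let $V\supset\sU$ be a vertex algebra with conformal vector $\omega_\sU+\omega'$, where $\omega'$ commutes with $\sU$. Suppose that $V$ is the sum of the generalized eigenspaces $V[h]$ of $L_0'$, that $h$ runs over a discrete set bounded below, and that each $V[h]$ lies in $\T$. Then $\Phi(V)=\bigoplus_h\Phi(V[h])$ is a vertex algebra. The algebra $\Heis$ and the commutant of $\sU$ map to commuting subalgebras of $\Phi(V)$, and the translation operator is that of $\omega_\Heis+\omega'$.

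The product is as follows. For morphisms $i_1:T_1\to V$ and $i_2:T_2\to V$ from tilting modules, write
\begin{equation}\label{eq:m}
Y(i_1\,\cdot\,,z)\,i_2\,\cdot=\sm(z)\,\Y(\,\cdot\,,z)\,\cdot\,,
\end{equation}
where $\sm(z)$ is a series in powers of $z$ and $\log z$ with coefficients in $\Hom_\sU(T_1\boxtimes T_2,V)$. Then $Y(\Phi(i_1)\,\cdot\,,z)\,\Phi(i_2)\,\cdot=\Phi(\sm(z))\,\Y(\,\cdot\,,z)\,\cdot\,$.
\end{lemma}

\begin{proof}
A holomorphic section $s$ of a bundle of blocks is the composition of a unique multivalued holomorphic function $\sm$, with values in a finite-dimensional space of morphisms, with a product of operators $\Y$. Define a section $\Phi(s)$ of Heisenberg blocks by using $\Phi(\sm)$ instead. Since $\Phi$ is a braided tensor functor, the map $s\mapsto\Phi(s)$ commutes with analytic continuation, with exchange of insertion points, and with forming products and iterates.

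The components of $Y(\,\cdot\,,z)$ with respect to the $V[h]$ are single-valued sections. This gives \eqref{eq:m} with a unique $\sm(z)$, and it defines a vertex operator on $\Phi(V)$ with integral powers of $z$. This operator is lower truncated, since weights in $\Phi(V)$ are bounded below for fixed charge.

Each component of the three-point function of $V$ is a rational section $s(z_1,z_2)$. In the three usual regions it is the sum, over an intermediate $V[h']$, of the products in the two orders and of the iterates. The corresponding series for $\sm(z_1,z_2)$ converge in these regions, because $\sm$ is obtained from $s$ by inverting a fundamental solution of a regular singular system. We may therefore apply $\Phi$ term by term. So the two products and the iterate in $\Phi(V)$ are expansions of one single-valued holomorphic function. It is rational by lower truncation, and the Jacobi identity follows.

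The vacuum axioms hold because $\Phi$ preserves the unit. The modes of the commutant are morphisms in $\T$, and they act on $\Phi(V)$ by their images under $\Phi$. Finally, the derivative of $\sm(z)$ is obtained by replacing $i_1$ with $L'_{-1}i_1$. This gives the translation operator.
\end{proof}

\section{The vertex operator algebras $\A^f$}

Decompose $\D^f=\bigoplus_h\D^f[h]$ with respect to the Virasoro algebra of $W^k(\g,f)$. By Proposition \ref{prop:cdo} and \eqref{eq:bound}, each $\D^f[h]$ has a finite dual Weyl filtration. The values of $h$ are non-negative and discrete, and $\D^f[0]=\sU$.

\begin{lemma}\label{lem:tilting}
Each $\D^f[h]$ is tilting. For $T=\bigoplus_{h'\leq h}\D^f[h']$, the component $T\boxtimes T\to\D^f[0]=\sU$ of $\sm(1)$ is a perfect pairing.
\end{lemma}

\begin{proof}
Let $\varepsilon$ be the coefficient of the vacuum in $\D^f[0]$. We claim that $\varepsilon\circ L_1=0$. The part of $L_1$ coming from $\sU$ does not contribute. The other part $L_1'$ maps $\D^f[1]$ to $\sU$, and only factors $\nabla(\lambda^*)$ with $\lambda$ in the root lattice can contribute. For such $\lambda\neq0$ the bound \eqref{eq:bound} exceeds one. For $\lambda=0$ we use that the weight one fields of $W^k(\g,f)$ are primary.

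Since $L_1$ is locally nilpotent,
\[
(v,w)=\varepsilon\big(Y(e^{L_1}e^{\pi iL_0}v,1)w\big)
\]
is an invariant bilinear form \cite{R}. It is non-degenerate because $\D^f$ is simple. Thus $\D^f[h]$ is its own contragredient, so it also has a Weyl filtration and is tilting. The restriction of the form to $T$ differs from the form defined by $\sm(1)$ by the automorphism $e^{L_1'}e^{\pi iL_0'}$ of $T$. This gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Define $\A^f=\Phi(\D^f)$. Tensor functors preserve perfect pairings. So by Lemma \ref{lem:tilting} a non-zero ideal of $\A^f$ meets $\Phi(\D^f[0])=\Heis$, and $\A^f$ is simple. Formula \eqref{eq:char} follows from Propositions \ref{prop:cdo} and \ref{prop:Phi}. We have
\[
\A^f=\bigoplus_\nu M_f(\nu)\otimes\Phi(T_\nu),
\]
where $M_f(\nu)$ is the quotient of $\Hom_\sU(T_\nu,\D^f)$ by the maps that are not split injective.

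Let $f=0$. Restriction to $\Delta(\hat\nu^*)\subset T_\nu$ maps $\Hom_\sU(T_\nu,\D)$ onto $\VV_k(\hat\nu)$, by \eqref{eq:sing}. No map in its kernel is injective. So $M_0(\nu)$ is a quotient of $\VV_k(\hat\nu)$. It is non-zero: the conformal weight of $\VV_k(\lambda)$ increases strictly along the dominance order, so $\hat\nu^*$ is a maximal weight among the factors of the first $\D[h]$ in which it occurs, and $T_\nu$ is a summand there.

By \eqref{eq:bound}, the only vectors of $\A^0$ of weight one and charge zero are the currents. Hence $\A^0$ has a non-degenerate invariant form. The contragredient of $M_0(\nu)$ is therefore again one of the highest weight modules $M_0(\nu')$. This forces $M_0(\nu)=\LL_k(\hat\nu)$.

For general $f$, taking classes of cocycles gives a natural map
\begin{equation}\label{eq:compare}
H_f(\Hom_\sU(T,\D))\longrightarrow\Hom_\sU(T,\D^f).
\end{equation}
Both sides are exact on Weyl filtered modules $T$, and the map is an isomorphism for Weyl modules by \eqref{eq:sing}. So it is an isomorphism on $\T$. Now $M_f(\nu)$ is the cokernel of precomposition with all non-split maps from $T_\nu$ to tilting modules. Exactness of $H_f$ gives $M_f(\nu)\cong H_f(\LL_k(\hat\nu))$, which is \eqref{eq:decomp}.

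The differential of the reduction complex is a derivation that commutes with $\sU$. If $i_1$ and $i_2$ take values in cocycles, then so do the coefficients of $\sm(z)$ in \eqref{eq:m}, by uniqueness. Their classes form the series $\sm(z)$ for $\D^f$. Hence \eqref{eq:compare} respects products, and $H_f(\A^0)\cong\A^f$ as vertex algebras.

By \eqref{eq:hat} and \eqref{eq:bound}, the summands of \eqref{eq:decomp} with $\nu\neq0$ have weights at least $ab(\nu,\rho)>0$. The weights lie in $\frac12\ZZ$ for $f=0$ by \eqref{eq:top} below, and hence for all $f$.
\end{proof}

\section{Generators and a free field realization}

From now on let $\A=\A^0$, $R=R_\A$ and $X=X_\A$. We write $v(z)$ for $Y(v,z)$. By currents we mean the fields of $\g\oplus\h$.

\subsection{Strong generators}

Let $\A_\mu$ be the subspace of charge $\mu$, and let $\A^\nu_\mu$ be the summand of \eqref{eq:decomp} labelled by $(\nu,\mu)$. Its top $V_{\hat\nu}\otimes E_\nu(\mu)$ has conformal weight
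\begin{equation}\label{eq:top}
ua(\nu,\rho)+\tfrac u2\big((\nu,\nu)-(\mu,\mu)\big).
\end{equation}
We call $\A^\nu_\mu$ \emph{extremal} if $\mu$ is a permutation of $\nu$.

For $I\subset\{1,\dots,d\}$ let $\mu_I\in P$ be the class of its indicator vector. A \emph{chamber} $\sigma$ is a maximal chain of subsets, and we identify it with the cone spanned by its $\mu_I$. We work with the dominant chamber. All statements hold for every chamber, by choosing another system of positive roots of $\sln{d}$.

The part of the product that goes from $\nu_1$ and $\nu_2$ to $\nu_1+\nu_2$ is a tensor product of three factors: an affine intertwining operator, the Cartan product $E_{\nu_1}\otimes E_{\nu_2}\to E_{\nu_1+\nu_2}$, and non-zero Fock intertwiners. The product of $\A^{\nu_1}_{\nu_1}$ and $\A^{\nu_2}_{\nu_2}$ has no other part. So $\B=\bigoplus_\nu\A^\nu_\nu$ is a subalgebra, and the affine intertwining operator is non-zero since $\A$ is simple. An intertwining operator between simple modules is determined by its restriction to the tops. It therefore restricts to a non-zero multiple of the Cartan product $V_{\hat\nu_1}\otimes V_{\hat\nu_2}\to V_{\hat\nu_1+\hat\nu_2}$.

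Define the \emph{excess} of a vector of weight $h$ and charge $\mu$ to be $h-ua(\mu,\rho)$. By \eqref{eq:top} it is a non-negative integer. The vectors of excess zero form the sum $\cS=\bigoplus_\nu V_{\hat\nu}$ of the tops in $\B$. Their fields commute with each other, and $\cS$ is a commutative algebra under the Cartan product.

\begin{proposition}\label{prop:gen}
The extremal summand of $\A_\mu$ maps onto $R_\mu$. Hence $\A$ is strongly generated by the currents and the extremal tops of charges $\mu_I$.
\end{proposition}

\begin{proof}
Let $\A^\nu_\mu$ be non-extremal. It suffices to show that its top lies in $C_2(\A)+\sum_{\nu'<\nu}\A^{\nu'}_\mu$, because this space is stable under the negative modes of the currents.

The space $E_\nu(\mu)$ is spanned by Cartan products of weight vectors of fundamental representations. These have weights $\mu_{I_1},\dots,\mu_{I_r}$. Since $(\mu,\mu)<(\nu,\nu)$, two of the sets are not nested. Splitting off one of them gives $\nu=\nu_1+\nu_2$ and $\mu=\mu_1+\mu_2$ with
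\[
e=u\big((\nu_1,\nu_2)-(\mu_1,\mu_2)\big)>0 .
\]
For $v_1$ and $v_2$ in the corresponding tops, the coefficient of $z^e$ in $v_1(z)v_2$ lies in $C_2(\A)$. By \eqref{eq:top} it is a non-zero multiple of their Cartan product, plus terms with $\nu'<\nu$. These Cartan products span the top.

The last claim follows since $\cS$ is generated by its fundamental summands.
\end{proof}

\subsection{Points of the associated variety}\label{sec:points}

Let $\mathsf V=(\CC^n)^*$. By Proposition \ref{prop:gen}, a point $\varphi\in X$ is determined by its values on the generators. We record them as
\[
\xi\in\mathfrak{sl}(\mathsf V),\qquad j=(j_1,\dots,j_d)\in\h,\qquad x_I\in\Lambda^{a|I|}\mathsf V .
\]
Here $j_i=\varphi(J_{\mu_{\{i\}}})$, and $x_I=1$ for the empty and the full set. Put $j_I=\sum_{i\in I}j_i$. For $v$ in a top of charge $\mu$ and dual bases $y_s,y^s$ of $\g$, the Sugawara construction gives
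\begin{equation}\label{eq:KZ}
L_{-1}v=\frac ua\sum_s(y^s)_{(-1)}(y_s)_{(0)}v-u\,(J_\mu)_{(-1)}v .
\end{equation}
In $R$ this says that $\xi x_I=aj_Ix_I$. The relations of $\cS$ say that the non-zero $x_I$ along a chain are decomposable and define a flag in $\mathsf V$.

For a chain $K=(\emptyset=K_0\subsetneq\dots\subsetneq K_r=\{1,\dots,d\})$, let $Z_K$ be the variety of tuples $(\xi,j,x_{K_1},\dots,x_{K_{r-1}})$ with the following properties:
\begin{itemize}
\item the $x_{K_t}$ are non-zero and decomposable, and they define a $\xi$-stable flag;
\item $j$ is constant on each $K_t\setminus K_{t-1}$, and this constant is the only eigenvalue of $\xi$ on the $t$-th quotient of the flag.
\end{itemize}
For a chamber $\sigma$, the variety $Z_\sigma$ is irreducible of dimension $2\ell+2(d-1)+da(a-1)$, where $\ell=a^2d(d-1)/2$. Let $X_\sigma\subset X$ be the open subset where $x_I\neq0$ for all $I\in\sigma$.

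\subsection{Localization}

Let $x\in V_{\hat\rho}\subset\cS$ be a highest weight vector. The modes $x_{(i)}$ with $i\geq0$ lower the excess, so $\mathrm{ad}\,x_{(-1)}$ is nilpotent on every field. We can therefore localize as in \cite{MSV}. The fields of $\A$ extend to $\F=\A[x_{(-1)}^{-1}]$ by
\[
v(z)\,x_{(-1)}^{-1}=\sum_{i\geq0}x_{(-1)}^{-i-1}\,(\mathrm{ad}\,x_{(-1)})^i\big(v(z)\big).
\]
The field $x(z)$ is inverted by a geometric series, and its inverse is local with respect to all these fields. So $\F$ is a vertex algebra. It is graded by excess and is strongly generated by $\A$ and $x^{-1}$. No power of $x$ vanishes, so $\F$ is non-zero and contains $\A$. It is simple, since every non-zero ideal meets $\A$.

The same formulas show that $\bigcup_rx_{(-1)}^{-r}C_2(\A)$ is stable under the $(-1)$-modes of the generators and contains the images of their lower modes. Hence $R_\F=R[x^{-1}]$.

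We also have $\F=\B[x_{(-1)}^{-1}]$. Indeed, $x_{(-1)}^r$ preserves the excess and adds $r\rho$ to the charge. By \eqref{eq:top}, the excess of the non-extremal summands of charge $\mu+r\rho$ tends to infinity with $r$. Thus $R_\F=R_\B[x^{-1}]$ as well.

\begin{proposition}\label{prop:free}
Let $\Pi$ be the half-lattice vertex algebra generated by $\Heis$, the highest weight vectors of $\cS$ and their inverses. Then
\[
\F\cong(\beta\gamma)^{\otimes\ell}\otimes\Pi\otimes L_{-a+a/u}(\sln{a})^{\otimes d}.
\]
Moreover $X_\sigma\cong Z_\sigma$, and the open subset of $X_\B$ defined by the same conditions is isomorphic to $X_\sigma$.
\end{proposition}

\begin{proof}
Let $\mathfrak l\oplus\mathfrak n$ be the standard parabolic subalgebra with $d$ blocks of size $a$. Let $\mathfrak l'=\sln{a}^{\oplus d}$, and let $N$ be the group of $\mathfrak n$. The excess zero part of $\F$ is $\F_0=\cS[x^{-1}]=\CC[N\times\mathbb T]$. Since $\F$ is a localization of $\B$, it is strongly generated by $\F_0$ and the currents.

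The currents of $\mathfrak n$ and $\CC[N]$ generate the chiral differential operators on $N$, that is, $\ell$ copies of the $\beta\gamma$ system. They commute with $\Pi$. The annihilation modes of both algebras are locally nilpotent on $\F$. By the usual Stone-von Neumann argument,
\[
\F=(\beta\gamma)^{\otimes\ell}\otimes\Pi\otimes C,
\]
where the commutant $C$ is simple, has $C_0=\CC$, and is generated by its part $C_1$ of excess one.

The Lie algebroid $\F_1/\F_0\partial\F_0$ \cite{GMS} is generated by the currents, and its isotropy Lie algebra at a point is $C_1$. So $C_1$ is a quotient of the stabilizer of that point in $\g\oplus\h$. This stabilizer is isomorphic to the opposite parabolic $\mathfrak l\oplus\mathfrak n^-$. The invariant form on $C_1$ is non-degenerate because $C$ is simple. So the weights of $C_1$ are symmetric about zero. Hence $\mathfrak n^-$ maps to zero and $C_1$ is a quotient of $\mathfrak l$.

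Each $y\in\mathfrak l'$ acts on the $\beta\gamma$ system as the quadratic current $y^{\beta\gamma}$ of the Wakimoto realization does \cite[Section 6.3]{F}. The differences $y-y^{\beta\gamma}$ lie in $C_1$ and are currents of level $k+n-a=-a+a/u$. Therefore $C$ is the tensor product of $L_{-a+a/u}(\sln{a})^{\otimes d}$ and a Heisenberg algebra of some rank $r_0$.

Now let $\varphi\in X$ with $\varphi(x)\neq0$. Acting by $N$, we may assume that the coordinates $\gamma$ vanish at $\varphi$. Then so do the $y^{\beta\gamma}$. By Proposition \ref{prop:DS}(3), the traceless parts of the diagonal blocks of $\xi$ are nilpotent. Their traces are given by \eqref{eq:KZ}. So $X_\F$ is a closed subvariety of the locus $x\neq0$ in $Z_\sigma$. The tensor decomposition shows that it has dimension $\dim Z_\sigma+r_0$. Hence $r_0=0$ and the two varieties agree. Translating by $G$ finishes the proof.
\end{proof}

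\section{The associated varieties}

\subsection{Irreducibility}

We first show that the open sets $X_\sigma$ meet each other, and then that they are dense.

\begin{lemma}\label{lem:meet}
Let $\varphi\in X_\sigma$ be a point with $\xi$ semisimple and $j$ generic. Then $x_I\neq0$ for every $I$.
\end{lemma}

\begin{proof}
Let $\mu=\mu_I$. For $v$ and $w$ in the extremal tops of charges $\mu$ and $-\mu$, put $\Psi(z)(v\otimes w)=\varphi(v(z)w)$. By \eqref{eq:point} this is a polynomial in $z^{-1}$ with constant term $x_I\otimes x_{I^c}$. It is non-zero, because its most singular coefficient is the invariant form of $\A$. By \eqref{eq:KZ} and \eqref{eq:point},
\[
\frac au\,\frac{d\Psi}{dz}=(\xi\otimes1-aj_I)\Psi+\frac{\Omega+a(\mu,\mu)}{z}\Psi,\qquad\Omega=\sum_sy^s\otimes y_s .
\]
Let $\Psi_rz^{-r}$ be the term with $r\geq0$ minimal. Since $j$ is generic, the eigenspace of $\xi$ in $\Lambda^{a|I|}\mathsf V$ for the eigenvalue $aj_I$ is a line $\CC e$. The coefficient of $z^{-r}$ in the equation shows that $\Psi_r\in e\otimes\Lambda^{n-a|I|}\mathsf V$.

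Project the coefficient of $z^{-r-1}$ to this subspace along the other eigenspaces of $\xi\otimes1$. Only the Cartan part of $\Omega$ survives, for a Cartan subalgebra containing $\xi$. Hence $-ra/u=(\lambda,\lambda')+a(\mu,\mu)$, where $\lambda$ and $\lambda'$ are weights of the two exterior powers. Both have square length $a(\mu,\mu)$, so the right hand side is non-negative. Thus $r=0$.
\end{proof}

\begin{lemma}\label{lem:special}
Let $\nu$ be dominant. If $r\in\A^\nu_\nu$ vanishes on $X_\sigma$ for the dominant chamber $\sigma$, then $r$ vanishes on $X$.
\end{lemma}

\begin{proof}
Fix $\varphi\in X$. We construct a point of $X_\sigma$ over an extension field with the same $\xi$ and $j$. Its remaining coordinates are leading coefficients of the fields of $\cS$.

Let $M$ be the space of functionals obtained from $\varphi$ by composing on the right with modes of $\B$. Let $\cO$ be the commutative algebra generated by the modes of the fundamental summands of $\cS$, modulo the annihilator of $\varphi$. By \eqref{eq:point}, each $w\in\cS$ gives a series $w(z)\in\cO[[z^{-1}]]$ with constant term $\varphi(w)$.

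\emph{Step 1: some coefficient of $x(z)$ is not nilpotent.} Let $h$ be the conformal weight of $x$. The vector $x^t$ lies in the lowest weight space of $\A_{t\rho}$. By the invariant form there is a $w$ such that $x(z)^tw=z^{-2th}\mathbf 1+\cdots$. So the coefficient of $z^{-2th}$ in $x(z)^t$ is non-zero in $\cO$, for every $t$. Suppose that the coefficients of $z^0,\dots,z^{-2h}$ in $x(z)$ were nilpotent. Then $x(z)^t=O(z^{-(2h+1)(t-c)})$ for a constant $c$, which is a contradiction for large $t$.

Choose a minimal prime $\mathfrak q\subset\cO$ modulo which $x(z)\neq0$. For the $i$-th fundamental summand of $\cS$, let $o_i\geq0$ be maximal such that all its fields are $O(z^{-o_i})$ modulo $\mathfrak q$. These numbers are finite because $x$ is a product of vectors from all fundamental summands. Extend them to an additive function $o$ on $P^+$.

\emph{Step 2: we remove the nilpotent coefficients.} For a current $y$, an integer $l\geq1$ and $s\in\cO$, we have
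\[
\varphi\circ s\circ y_{(-l)}=\delta_{l,1}\varphi(y)\,\varphi\circ s+\varphi\circ D_{y,l}(s),
\]
where $D_{y,l}=[\,\cdot\,,y_{(-l)}]$ is a derivation of $\cO$. It lowers mode indices by $l$.

Let $W\subset\mathfrak q$ be spanned by the coefficients of $z^{-t}$, $t<o_i$, in the fields of the $i$-th fundamental summand, for all $i$. This space is finite-dimensional. The $D_{y,l}$ preserve it and act on it jointly nilpotently. Since $\mathfrak q$ is minimal, a power of $W$ vanishes in $\cO_{\mathfrak q}$. Take the last non-zero power, with the convention $W^0=\CC$. It contains an element $e$ that is non-zero in $\cO_{\mathfrak q}$ and is killed there by $W$ and by all $D_{y,l}$.

The elements of $M$ that are killed by a lift of some $s\notin\mathfrak q$ form a submodule, because $[s,[s,y_{(l)}]]=0$. Let $\psi$ be the image of $\varphi\circ e$ in the quotient. Its annihilator in $\cO$ lies in $\mathfrak q$, and
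\begin{equation}\label{eq:psi}
\psi\circ y_{(-l)}=\delta_{l,1}\varphi(y)\psi\quad(l\geq1),\qquad\psi\circ w(z)=O(z^{-o(\nu')})\quad(w\in V_{\hat\nu'}\subset\cS).
\end{equation}

\emph{Step 3: the new point.} We claim that for every $v\in\A^{\nu'}_{\nu'}$ there is a $\chi(v)\in\cO$ with
\[
\psi\circ v(z)=z^{-o(\nu')}\big(\psi\circ\chi(v)+O(z^{-1})\big).
\]
The algebra $\B$ is spanned by negative modes of currents applied to differential monomials in $\cS$. For differential monomials the claim follows from \eqref{eq:psi}, and $\chi=0$ if a derivative occurs. Next, write $y(z)=y_+(z)+y_-(z)$ for the regular and singular parts. Then
\[
\psi\circ(y_{(-1)}v)(z)=\psi\circ y_+(z)v(z)+\psi\circ v(z)y_-(z).
\]
The first term is $\varphi(y)\,\psi\circ v(z)$ and the second has lower order. So we can take $\chi(y_{(-1)}v)=\varphi(y)\chi(v)$. In the same way $\chi(y_{(-l)}v)=0$ for $l\geq2$.

The class of $\chi(v)$ modulo $\mathfrak q$ is uniquely determined by $v$. The formulas above show that it vanishes on $C_2(\B)$ and defines an algebra homomorphism $\chi:R_\B\to\cO/\mathfrak q$. By the choice of the $o_i$, it is non-zero on each fundamental summand. By Proposition \ref{prop:free} it is a point of $X_\sigma$ over the fraction field of $\cO/\mathfrak q$. Hence $\chi(r)=0$.

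In $R_\B$ write $r=\sum_tp_t(\xi,j)w_t$ with $w_t\in V_{\hat\nu}$. The points $\chi$ and $\varphi$ agree on $\xi$ and $j$. If $o(\nu)=0$, they also agree on the $w_t$. If $o(\nu)>0$, then all $\varphi(w_t)$ vanish. In both cases $\varphi(r)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
The open sets $X_\sigma$ are irreducible by Proposition \ref{prop:free}, and they meet by Lemma \ref{lem:meet}. So they have a common closure, whose ideal is graded by charge. Take an element of charge $\mu$ in this ideal, and a chamber that contains $\mu$. By Proposition \ref{prop:gen} the element lifts to the extremal summand. By Lemma \ref{lem:special} it vanishes on $X$. Thus $X$ is the closure of $X_\sigma$.

The description of the variety of $\A^f$ and its strong finite generation follow from Theorem \ref{thm:A} and Propositions \ref{prop:DS}(2) and \ref{prop:gen}.
\end{proof}

By density, at every point of $X$ with $x_I\neq0$,
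\begin{equation}\label{eq:charpoly}
\xi\text{ has characteristic polynomial }\prod_{i\in I}(z-j_i)^a\text{ on the subspace defined by }x_I .
\end{equation}
This includes the case of the full set, where the subspace is $\mathsf V$.

\subsection{The Higgs branch}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Let $f$ be principal and $X'=X\times_\g S_f$. The action map $G\times X'\to X$ is smooth. So $X'$ is reduced, and each $X'_\sigma=X'\cap X_\sigma$ is dense in it.

By \eqref{eq:charpoly}, $\xi\in S_f$ is a polynomial function of $j$. Since $\xi$ is regular, it has exactly one stable subspace with the characteristic polynomial in \eqref{eq:charpoly}. This is the kernel of $\prod_{i\in I}(\xi-j_i)^a$, and these kernels form a vector bundle over $\h$. Let $e_I(j)$ be a homogeneous nowhere vanishing section of its determinant. At $j=0$ it is dual to the highest weight vector of $\Lambda^{a|I|}\CC^n$. By homogeneity, its value on that vector is a non-zero constant, which we take to be one.

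Hence $x_I=t_Ie_I(j)$ on $X'$, where $t_I$ is the function given by the highest weight vector. For $\mu=\sum_s\mu_{I_s}$ with nested $I_s$, put $t_\mu=\prod_st_{I_s}$. Let $\nu$ be the dominant permutation of $\mu$. After reduction, $t_\mu$ has weight
\[
ua(\nu,\rho)-(\hat\nu,\rho_\g)=ab(\nu,\rho)=\frac{ab}2\sum_{\alpha>0}|(\alpha,\mu)| .
\]
By Proposition \ref{prop:free}, $X'_\sigma\cong\h\times\mathbb T$ with coordinates $j$ and $t_I$, $I\in\sigma$. By Proposition \ref{prop:gen}, $\CC[X']=\bigoplus_\mu\CC[\h]t_\mu$. The Poisson bracket satisfies $\{J_\beta,t_\mu\}=(\beta,\mu)t_\mu$. If $\mu$ and $\mu'$ lie in one chamber, then $\{t_\mu,t_{\mu'}\}=0$, since its weight is less than that of $t_{\mu+\mu'}$.

For each chamber $\sigma$, extend $\mu\mapsto t_\mu$ from $\sigma$ to a homomorphism $\mu\mapsto t^\sigma_\mu$ from $P$ to $\CC(X')^\times$. Let $\sigma$ and $\sigma'$ be adjacent along the wall of a root $\alpha$ that is positive on $\sigma$. The two homomorphisms agree on $\alpha^\perp\cap P$. Hence
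\[
t^{\sigma'}_\mu=g(j)^{-(\alpha,\mu)}\,t^\sigma_\mu
\]
for a homogeneous rational function $g$ on $\h$. Both $t_\mu^\sigma$ and $t_\mu^{\sigma'}$ Poisson commute with $t^\sigma_{\mu'}$ for $\mu'\in\alpha^\perp\cap P$. So $g$ is constant along $\alpha^\perp$, and it is a multiple of a power of $\alpha$. Comparing weights shows that this power is $ab$.

Now cross walls one at a time, starting from the dominant chamber $\sigma$. After rescaling the $t_\mu$ we obtain
\[
t_\mu=\prod_{\alpha>0}\alpha^{ab\max(0,-(\alpha,\mu))}\;t^\sigma_\mu .
\]
This gives \eqref{eq:coulomb}.
\end{proof}

\subsection{Symplectic leaves}

It remains to prove that all $\A^f$ are quasi-lisse. We need one more relation on $X$.

\begin{lemma}\label{lem:split}
At a point of $X$, suppose that $x_{I\cup J}\neq0$, that $x_{I\cap J}\neq0$, and that $j_i\neq j_l$ for all $i\in I\setminus J$ and $l\in J\setminus I$. Then $x_I\neq0$.
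\end{lemma}

\begin{proof}
Let $\varpi:\Lambda^{a|I|}\mathsf V\otimes\Lambda^{a|J|}\mathsf V\to\Lambda^{a|I\cup J|}\mathsf V\otimes\Lambda^{a|I\cap J|}\mathsf V$ be the $G$-map that moves $a|J\setminus I|$ vectors from the second factor to the first. On decomposable vectors with a common factor $w$ of degree $a|I\cap J|$, it is
\[
(w\wedge p)\otimes(w\wedge p')\mapsto\pm(w\wedge p\wedge p')\otimes w .
\]
Hence $\varpi(x_I\otimes x_J)=\Theta\cdot x_{I\cup J}\otimes x_{I\cap J}$ for a $G\times\mathbb T$-invariant rational function $\Theta$ on $X$.

Choose a chamber $\sigma$ that contains $I\cap J$ and $I\cup J$. On $X'_\sigma\cong\h\times\mathbb T$ the function $\Theta$ is regular and $\mathbb T$-invariant, so it is a polynomial in $j$. Since $G\cdot X'_\sigma$ is dense, the identity holds on all of $X$ with this polynomial.

It suffices to show that $\Theta(j)\neq0$ for $j$ as in the statement. Take a point of $X'_\sigma$ over $j$. By \eqref{eq:coulomb}, $t_It_J$ is a non-zero multiple of
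\[
\prod_{i\in I\setminus J,\ l\in J\setminus I}(j_i-j_l)^{ab}\;t_{I\cup J}\,t_{I\cap J}.
\]
So $x_I$ and $x_J$ are non-zero at this point. Modulo the subspace of $x_{I\cap J}$, their subspaces have disjoint spectra by \eqref{eq:charpoly}, and hence they are independent. Thus $\varpi(x_I\otimes x_J)\neq0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:B}]
Let $Y\subset X$ be an irreducible closed Poisson subvariety. We show that it is generically symplectic. Choose a chain $K$ that is maximal among the chains for which no $x_{K_t}$ vanishes identically on $Y$. Let $Y^\circ\subset Y$ be the open subset where all $x_{K_t}$ are non-zero.

On $Y^\circ$, the vector $j$ is constant on each $K_t\setminus K_{t-1}$. Otherwise we could split this set according to the values of $j$, and Lemma \ref{lem:split} would refine $K$. Together with \eqref{eq:charpoly}, this gives a map $Y^\circ\to Z_K$.

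This map is an embedding. Suppose that $x_I$ and $x_J$ do not vanish identically on $Y$. Their product has charge $\mu_{I\cup J}+\mu_{I\cap J}$. By Proposition \ref{prop:gen}, neither $x_{I\cup J}$ nor $x_{I\cap J}$ vanishes identically on $Y$. The same then holds for each $(J\cap K_t)\cup K_{t-1}$. By maximality of $K$, the set $J$ is a union of sets $K_t\setminus K_{t-1}$. So $\mu_J+\sum_t\mu_{K_t}$ is a non-negative combination of the $\mu_{K_t}$. By Proposition \ref{prop:gen} again, $x_J$ is a regular function of $\xi$, $j$ and the $x_{K_t}$ on $Y^\circ$.

Let $P_K\subset G$ be the stabilizer of a flag of type $K$. The $x_{K_t}$ define a map $Z_K\to G/[P_K,P_K]$, and they Poisson commute. The Hamiltonian vector fields of $\xi$ give the action of $G$, which is transitive on this base. Those of the $x_{K_t}$ translate $\xi$ along the cotangent space of the base. This space is the sum of the nilradical of $\mathrm{Lie}\,P_K$ and the centre of its Levi factor.

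Stratify $Z_K$ by the Jordan types of $\xi$ on the quotients of the flag. There are finitely many strata, and these vector fields span the tangent spaces of each. They are also tangent to $Y$. A dense open subset of $Y^\circ$ lies in one stratum, so they span its tangent spaces. Hence $Y$ is generically symplectic.

By Noetherian induction, $X$ has finitely many symplectic leaves. The slice $S_f$ is a Poisson transversal. So the leaves of $X\times_\g S_f$ are the connected components of its intersections with the leaves of $X$, and they are finite in number.
\end{proof}

\end{document}
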